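% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}

\def\R{\Bbb R}
\def\T{\Bbb T}
\def\Z{\Bbb Z}
\def\cR{\Cal R}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\Id{\operatorname{Id}}

\topmatter
\title Rotation Intervals and Periodic Points for Torus Homeomorphisms \endtitle

\abstract
We determine which line segments are rotation sets of homeomorphisms of $\T^2$ homotopic to the identity. A segment occurs if and only if it has rational slope and contains a rational point, or has irrational slope and a rational endpoint, or lies on a line of irrational slope with no rational point. All of these occur for area preserving homeomorphisms, and no other segment can even be an edge of a rotation set. This settles the remaining case, that of rational slope, of the Franks--Misiurewicz conjecture. It follows that an area preserving homeomorphism whose rotation set is a segment has a periodic point exactly when the line containing the segment has rational slope or passes through a rational point. If the slope is rational, the rotation vectors of periodic points are dense in the segment.
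\endabstract
\endtopmatter

\document

Every real number is the rotation number of a circle homeomorphism, and the arithmetic of that number decides whether there are periodic points. For a lift $F$ of a homeomorphism $f:\T^2\to\T^2$ homotopic to the identity, the corresponding invariant is a compact convex subset $\cR(F)$ of the plane. One would again like to know which values it takes and when it forces periodic points.

Suppose $\cR(F)$ is an interval and $f$ preserves area. Franks [F] proved that each rational point of $\cR(F)$ comes from a periodic orbit. This gives nothing unless the interval contains a rational point, and he asked which intervals actually occur.

In this article we answer that question. An interval of rational slope must contain rational points, and so in the area preserving case it forces infinitely many periodic orbits. The same argument restricts the edges of rotation sets with interior. In the other direction, we realize every interval lying on a line of irrational slope without rational points. Together with a theorem of Le Calvez and Tal, these results give the complete list of rotation sets with empty interior.

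\heading \S1 Background and Definitions \endheading

Throughout, $f$ is a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the identity and $F:\R^2\to\R^2$ is a lift. An {\it interval\/} in the plane is a compact segment of positive length. A point is {\it rational\/} if both its coordinates are. Vertical lines are considered to have rational slope.

\proclaim{(1.1) Definition} The rotation set $\cR(F)$ consists of all limits of sequences
$$\frac{F^{n_i}(z_i)-z_i}{n_i},\qquad z_i\in\R^2,\quad n_i\to\infty .$$
An interval $I$ is an edge of $\cR(F)$ if $I=\cR(F)\cap\ell$ for a line $\ell$ bounding a closed half plane which contains $\cR(F)$.
\endproclaim

Thus a rotation set which is an interval is an edge of itself. The rotation vector of a point $z$ is $\lim (F^n(z)-z)/n$, when this exists. That of an invariant probability measure $\mu$ is $\rho_\mu(F)=\int (F-\Id)\,d\mu$.

We use the following facts from [MZ]. The set $\cR(F)$ is compact and convex, it is the set of all the vectors $\rho_\mu(F)$, and each of its extreme points is $\rho_\mu(F)$ for an ergodic $\mu$. For $q\ge1$ and $w\in\Z^2$ we have $\cR(F^q-w)=q\cR(F)-w$. Conjugating by a homeomorphism of the torus transforms $\cR(F)$ by the induced element of $GL(2,\Z)$.

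Our starting point is the main result of [F].

\proclaim{(1.2) Theorem} If $f$ preserves area and $\cR(F)$ is an interval, then every rational point of $\cR(F)$ is the rotation vector of a periodic point.
\endproclaim

Jonker and Zhang [JZ] removed the hypothesis on area when the slope is irrational. Kocsard and Koropecki [KK] replaced it in general by the curve intersection property. These results also start from a rational point already known to be in $\cR(F)$.

Franks and Misiurewicz [FM] conjectured that an interval can be a rotation set only if it has rational slope and contains rational points, or has irrational slope and a rational endpoint. One part of this is Theorem C of Le Calvez and Tal [LT].

\proclaim{(1.3) Theorem} The frontier of $\cR(F)$ contains no interval of irrational slope having a rational point in its relative interior.
\endproclaim

Another part is false. Avila has announced a minimal diffeomorphism whose rotation set is an interval of irrational slope without rational points (see [LT] and [Ko]).

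There remains the case of rational slope. A counterexample cannot be an extension of an irrational circle rotation, by Koropecki, Passeggi and Sambarino [KPS]. It cannot be minimal, by that result and the work of Kocsard [Ko]. It must have unbounded deviations transverse to the interval, by Passeggi and Sambarino [PS]. For diffeomorphisms this case was stated by Kwapisz [Kw], but the later literature treats it as open; see the discussion in [KPS]. Our proof does not depend on any of these four papers.

\proclaim{(1.4) Definition} An interval $I$ on a line $\ell$ is admissible if one of the following holds.
\roster
\item"(a)" $\ell$ has rational slope and contains a rational point.
\item"(b)" $\ell$ has irrational slope and an endpoint of $I$ is rational.
\item"(c)" $\ell$ has irrational slope and contains no rational point.
\endroster
\endproclaim

We can now state the main result.

\proclaim{Theorem} Let $I$ be an interval on a line $\ell$.
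\roster
\item If $I$ is an edge of $\cR(F)$, and in particular if $I=\cR(F)$, then $I$ is admissible.
\item If $I$ is admissible, then $I=\cR(F)$ for a lift $F$ of an area preserving homeomorphism $f$. In case {\rm (c)}, $f$ can be chosen minimal.
\item Suppose $f$ preserves area and $\cR(F)=I$. Then $f$ has a periodic point if and only if $\ell$ has rational slope or contains a rational point. If the slope is rational, the rational points are dense in $I$ and each is the rotation vector of a periodic point. If the slope is irrational, the rotation vector of any periodic point is an endpoint of $I$.
\endroster
\endproclaim

Part (1) assumes neither smoothness nor preservation of area. It shows, for instance, that the square $[0,\sqrt2]^2$ is not a rotation set. Since each single point is the rotation set of a translation, parts (1) and (2) classify the rotation sets with empty interior.

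Two questions are not addressed here. Our examples of type (c) are only homeomorphisms, and we do not decide which of these intervals occur for diffeomorphisms. Nor do we decide which admissible intervals are edges of rotation sets with interior.

The main tool for part (1) is Carath\'eodory's theory of prime ends, in the following form (see [M]).

\proclaim{(1.5) Theorem} Let $U$ be a connected open subset of the sphere whose complement is a continuum with more than one point. Then $U$ can be compactified to a closed disk by adding a circle of prime ends. An arc which lies in $U$ except for one endpoint converges at that end to a single prime end. A homeomorphism of the sphere carrying $U$ onto $U'$ induces a homeomorphism between their compactifications.
\endproclaim

We also need a standard remark from ergodic theory.

\proclaim{(1.6) Lemma} Suppose $g$ preserves a probability measure and $Y$ is a finite measurable function. If $Y\circ g-Y$ is bounded, then its integral is zero.
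\endproclaim

\demo{Proof} Let $Y_n$ be $Y$ truncated at $\pm n$. Then $Y_n\circ g-Y_n$ has integral zero, is dominated by $|Y\circ g-Y|$, and converges to $Y\circ g-Y$. \qed
\enddemo

\heading \S2 Proof of the Main Theorem \endheading

We write $x,y$ for the coordinate functions on $\R^2$, and $T_1,T_2$ for the translations by $(1,0)$ and $(0,1)$. The theorem rests on two propositions. The first is proved in this section and the second in \S3.

\proclaim{(2.1) Proposition} If the maximum of $y$ on $\cR(F)$ is irrational, then it is attained at only one point.
\endproclaim

\proclaim{(2.2) Proposition} Every admissible interval is the rotation set of a lift of an area preserving homeomorphism, which in case {\rm (c)} can be chosen minimal.
\endproclaim

To deduce the theorem we change basis in the group generated by $F$, $T_1$ and $T_2$. This device is due to Kwapisz [Kw]. We prove the case we need.

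\proclaim{(2.3) Lemma} If $y>0$ on $\cR(F)$, then there is a lift $G$ of a torus homeomorphism homotopic to the identity with
$$\cR(G)=\{(1/y,\,-x/y) : (x,y)\in\cR(F)\}.$$
\endproclaim

\demo{Proof} For all large $j$ and all $z$, the ratio $(y(F^jz)-y(z))/j$ lies between two positive constants. Hence the group $\{F^jT_1^k\}\cong\Z^2$ acts on $\R^2$ freely, properly discontinuously and with compact quotient. The quotient is a closed surface with fundamental group $\Z^2$, so it is a torus. Therefore there is a homeomorphism $h$ of $\R^2$ with $hFh^{-1}=T_1$ and $hT_1h^{-1}=T_2$. The map $G=hT_2h^{-1}$ commutes with $T_1$ and $T_2$, so it lifts a torus homeomorphism homotopic to the identity.

A vector $(u,v)$ is in $\cR(G)$ if and only if there are integers $n_i\to\infty$ and $j_i,k_i$ with $(j_i,k_i)/n_i\to(u,v)$, and a compact set $K'$ such that $G^{n_i}(K')$ meets $K'+(j_i,k_i)$ for all $i$. With $K=h^{-1}(K')$, the last condition says that
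$$F^{j_i}(K)\cap\bigl(K+(-k_i,n_i)\bigr)\ne\emptyset .$$
Under this condition $n_i\to\infty$ if and only if $j_i\to\infty$, and then $n_i/j_i$ eventually lies between two positive constants. So $(u,v)\in\cR(G)$ if and only if $u>0$ and $(-v/u,1/u)\in\cR(F)$. \qed
\enddemo

\demo{Proof of the Theorem} Let $I\subset\ell$ be an edge of $\cR(F)$, and suppose first that $\ell$ has rational slope. After a change of coordinates in $SL(2,\Z)$, we have $\ell=\{y=\alpha\}$ and $\cR(F)\subset\{y\le\alpha\}$. By (2.1), $\alpha$ is rational, so (a) holds.

Suppose next that $\ell$ has irrational slope. If it contains no rational point, (c) holds. Otherwise let $\nu\in\ell$ be rational. By (1.3), $\nu$ is not in the relative interior of $I$, so to obtain (b) we must exclude $\nu\notin I$.

In that case $\nu\notin\cR(F)$. Replacing $F$ by $F^q-q\nu$, where $q\nu\in\Z^2$, we may assume $\nu=0$. Some linear form is positive on $\cR(F)$, and by compactness we can take it to be integral and primitive. After a change of coordinates this form is $y$, and $\ell=\{x=\beta y\}$ with $\beta$ irrational. The set $\cR(G)$ of (2.3) then has an edge on the line $\{y=-\beta\}$, which the previous case forbids. This proves (1).

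Part (2) is (2.2). For (3), if $\ell$ has rational slope then by (1) it contains a rational point. Rational points are then dense in $\ell$, and (1.2) applies to those in $I$. If the slope is irrational, $\ell$ contains at most one rational point. By (1) such a point is an endpoint of $I$, and by (1.2) it comes from a periodic point. Conversely, the rotation vector of a periodic point is a rational point of $I$. \qed
\enddemo

The proof of (2.1) takes three lemmas. We construct an increasing family of annuli permuted by $F$, and compare the horizontal speed of a measure with the average rotation of their circles of prime ends. The point is that a typical orbit follows the prime ends of a suitably chosen annulus of the family.

In these lemmas, $\alpha$ is the maximum of $y$ on $\cR(F)$ and is irrational. Fix a positive integer $D$ which bounds both coordinates of $F(z)-z-(0,\alpha)$ in absolute value, and put
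$$s_n(z)=y(F^nz)-n\alpha,\qquad n\in\Z .$$
Then $s_n\circ F=s_{n+1}+\alpha$ and $|s_{n+1}-s_n|\le D$.

Let $\Sigma$ be the sphere obtained from the annulus $\R^2/T_1$ by adding an upper end $N$ and a lower end $S$. The maps $F$ and $T_2$ induce homeomorphisms of $\Sigma$ fixing $N$ and $S$. We give $y$ and $s_n$ the value $+\infty$ at $N$ and $-\infty$ at $S$.

The sets in the first lemma are a form of the stable sets at infinity of Kocsard and Pereira-Rodrigues [KP], which are also central in [Ko]. The construction goes back to Birkhoff.

\proclaim{(2.4) Lemma} There are nonempty closed $T_1$-invariant sets $\Lambda_t\subset\{y\ge t\}\subset\R^2$, $t\in\R$, decreasing in $t$, such that
$$F(\Lambda_t)=\Lambda_{t+\alpha},\qquad T_2(\Lambda_t)=\Lambda_{t+1},$$
and such that $(\Lambda_t/T_1)\cup\{N\}$ is a continuum with connected complement in $\Sigma$.
\endproclaim

\demo{Proof} For a nonempty interval $J$ of integers, let $K_t(J)$ be the component of $N$ in the compact set
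$$\{z\in\Sigma : s_n(z)\ge t\text{ for all }n\in J\}.$$
These continua decrease as $t$ or $J$ increases, and
$$T_2K_t(J)=K_{t+1}(J),\qquad FK_t(J)=K_{t+\alpha}(J-1).$$
If $J$ is an increasing union of intervals $J_k$, then $K_t(J)=\bigcap_kK_t(J_k)$. Comparing $t$ with its integer part, we obtain the following.

\smallskip\noindent
$(*)$ If $K_0(J)=\{N\}$, then for every $M$ there is $k$ such that $K_t(J_k)\subset\{y>t+M\}$ for all $t$.
\smallskip

Put $P_t=K_t([0,\infty))$. We first show that $P_0\ne\{N\}$. If not, $(*)$ gives $n$ with $K_t([0,n])\subset\{y>t+D\}$ for all $t$. For $p\ge n$ the continuum $F^{-1}K_{t+\alpha}([0,p])=K_t([1,p+1])$ then lies in $\{y>t\}$, and hence in $K_t([0,p+1])$. By induction,
$$F^{-k}K_{t+k\alpha}([0,n])\subset K_t([0,n+k]).$$
By $(*)$, choose $k\ge1$ so that the right side lies in $\{y>t+nD+1\}$ for all $t$. Given $z$, define $t$ by $y(F^kz)=t+k\alpha+nD$. Since $K_u([0,n])\supset\{y\ge u+nD\}$ for every $u$, the inclusion gives $y(z)>t+nD+1$. Thus $y(F^kz)-y(z)<k\alpha-1$ for every $z$. This implies $y\le\alpha-1/k$ on $\cR(F)$, a contradiction.

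Next we show that $K_0(\Z)\ne\{N\}$. If not, choose $k\ge1$ with $K_t([-k,\infty))\subset\{y>t+1\}$ for all $t$. For $j\ge k$ we have
$$F^jP_t=K_{t+j\alpha}([-j,\infty))\subset\{y>t+j\alpha+1\}.$$
Hence $F^kP_t\subset P_{t+k\alpha+1}$, and so $F^{jk}P_0\subset\{y\ge j(k\alpha+1)\}$ for all $j\ge1$. The orbit of a point of $P_0\setminus\{N\}$ then yields a vector in $\cR(F)$ with $y\ge\alpha+1/k$, again a contradiction.

It follows that $K_t(\Z)\ne\{N\}$ for every $t$. Remove from $\Sigma$ the component of $S$ in $\Sigma\setminus K_t(\Z)$. What remains is a continuum in $\{y\ge t\}$ with connected complement, and we let $\Lambda_t$ be its preimage in $\R^2$. \qed
\enddemo

Let $U_t=\R^2\setminus\Lambda_t$. This is the universal cover of the open disk $(U_t/T_1)\cup\{S\}$ punctured at $S$. Conjugating by a horizontal translation, we may assume that $\Lambda_1$ contains a point $(0,C)$. Then every $\Lambda_t$ meets the line $\{x=0\}$, and the height $y_t$ of the lowest point of intersection satisfies
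$$t\le y_t\le t+C,\qquad y_{t+1}=y_t+1 .$$

The rays $r_t^j=\{j\}\times(-\infty,y_t)$, $j\in\Z$, are the lifts of an arc joining $S$ to the boundary of the disk. They cut $U_t$ into regions $W_t^j$, where $W_t^j$ lies between $r_t^j$ and $r_t^{j+1}$. Define
$$k_t(z)=j\quad\text{for } z\in W_t^j\cup r_t^j,\qquad\qquad c_t(z)=k_{t+\alpha}(Fz)-k_t(z).$$
Note that $k_t(z)$ is the integer part of $x(z)$ when $y(z)<t$. Also $k_t\circ T_1=k_t+1$ and $k_{t+1}\circ T_2=k_t$.

These are Borel functions of $(t,z)$. Indeed, $k_t(z)$ can be computed by counting, with signs, the crossings of the rays by a polygonal path in $U_t$ from $(0,1)\times(-\infty,t)$ to $z$. We may take all vertices but the last to be rational, and both $U_t$ and $y_t$ are monotone in $t$.

\proclaim{(2.5) Lemma} We have $|c_t(z)|\le D+1$ for all $t$ and all $z\in U_t$. Moreover, there are $\eps>0$ and a bounded Borel function $m:\R\to\R$ of period one such that
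$$|c_t(z)-m(t)|\le10$$
whenever $z\in U_t$ and either $y(z)>t+C+D$ or $\dist(z,\Lambda_t)<\eps$.
\endproclaim

\demo{Proof} For the first assertion we may assume that $z$ lies in the connected set $W=W_t^0\cup r_t^0$. Let $j=-D-1$ or $j=D+2$. The connected set $F^{-1}(r_{t+\alpha}^j)\subset U_t$ lies in the strip $|x-j|\le D$, so it misses $r_t^0$ and $r_t^1$. Its points with $y<t$ are outside $W$, and hence all its points are. Thus $F(W)$ misses both rays $r_{t+\alpha}^j$. It contains points with $y<t+\alpha$ and $-D\le x\le D+1$, so it lies between them. This gives $|c_t(z)|\le D+1$.

For the second assertion, compactify the disk $(U_t/T_1)\cup\{S\}$ as in (1.5), remove $S$, and pass to the universal cover. This attaches a boundary line to $U_t$. Identify that line with $\R$ so that $T_1$ acts by $\xi\mapsto\xi+1$ and $r_t^j$ lands at $j$. The closure of $W_t^j$ then meets the line in $[j,j+1]$.

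The map $F$ induces a homeomorphism $\phi_t:\R\to\R$ from the boundary line of $U_t$ to that of $U_{t+\alpha}$. It commutes with $\xi\mapsto\xi+1$, so it is increasing and
$$|\phi_t(\xi)-\xi-\phi_t(0)|\le1\qquad\text{for all }\xi. \tag1$$

Let $\sigma$ be an arc from $z$ to a point of $\Lambda_t$, lying in $U_t$ except for that endpoint. It lands at a point $\xi$ of the boundary line. If $\sigma$ meets at most one of the rays $r_t^j$, it lies in $W_t^{j-1}\cup r_t^j\cup W_t^j$ for some $j$, and so $|k_t(z)-\xi|\le2$. If also $F(\sigma)$ meets at most one of the rays $r_{t+\alpha}^j$, then $|k_{t+\alpha}(Fz)-\phi_t(\xi)|\le2$. By (1), the existence of such an arc implies
$$|c_t(z)-\phi_t(0)|\le5. \tag2$$

Choose $\eps<1$ so that $F$ takes sets of diameter less than $\eps$ to sets of diameter less than $1$. If $\dist(z,\Lambda_t)<\eps$, the segment from $z$ to a nearest point of $\Lambda_t$ is such an arc.

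Suppose instead that $y(z)>t+C+D$. The horizontal line through $z$ meets $\Lambda_t$, because the continuum in (2.4) joins $N$ to a point of height $y_t$. Let $\sigma$ be the horizontal segment from $z$ to a nearest point of $\Lambda_t$ on this line. Then $\sigma$ lies above height $y_t$ and $F(\sigma)$ lies above height $y_{t+\alpha}$, so neither meets any of the corresponding rays. Hence (2) holds in both situations.

Finally put
$$m(t)=\liminf_{n\to\infty}c_t(0,\,y_t-1/n).$$
This function is bounded, Borel and of period one. Since (2) applies to $(0,y_t-1/n)$ for large $n$, we have $|m(t)-\phi_t(0)|\le5$, and the lemma follows. \qed
\enddemo

\proclaim{(2.6) Lemma} If $\mu$ is an ergodic invariant probability measure with $\rho_\mu(F)=(a,\alpha)$, then
$$\Bigl|\,a-\int_0^1m(t)\,dt\,\Bigr|\le10 .$$
\endproclaim

\demo{Proof} For $z\in U_t$ put $X_t(z)=k_t(z)-x(z)$, and let $\Delta=x\circ F-x$, so that $\int\Delta\,d\mu=a$. Then $X_t\circ T_1=X_t$ and $X_{t+1}\circ T_2=X_t$. We have $|X_t(z)|\le1$ when $y(z)<t$, and
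$$X_{t+\alpha}(Fz)-X_t(z)=c_t(z)-\Delta(z). \tag3$$
By (2.5), the right side is at most $B=2D+1$ in absolute value. We shall choose $t$ as a function of the point and integrate (3).

On $\R^2$, ``almost everywhere'' refers to the lift of $\mu$. Call a measurable function $\eta$ a {\it height function\/} if it is finite almost everywhere and satisfies, almost everywhere,
$$\eta\circ T_1=\eta,\qquad \eta\circ T_2=\eta+1,\qquad \eta\circ F=\eta+\alpha .$$
The distribution of $\eta$ modulo $1$ is invariant under rotation by $\alpha$. Since $\alpha$ is irrational, it is Lebesgue measure.

Let $H(z)=\sup\{t: z\in\Lambda_t\}$, with $\sup\emptyset=-\infty$. This Borel function is at most $y$ and satisfies the three identities above, and $z\in U_t$ whenever $t>H(z)$. By ergodicity, either $H$ is a height function or $H=-\infty$ almost everywhere.

\smallskip
{\it Case 1: some height function $\eta$ exists.} For $n\ge1$ put
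$$\tau_n=\max(H+1/n,\ \eta-n).$$
This is a height function, and $z\in U_{\tau_n(z)}$. The function $Y_n(z)=X_{\tau_n(z)}(z)$ descends to $\T^2$, and by (3) we have $Y_n\circ f-Y_n=c_{\tau_n}-\Delta$. From (1.6) and the uniform distribution of $\tau_n$ we get
$$\int c_{\tau_n(z)}(z)\,d\mu=a,\qquad \int m(\tau_n(z))\,d\mu=\int_0^1m(t)\,dt .$$
The integrands are uniformly bounded. By Fatou's lemma it suffices to show that, for almost every $z$, they differ by at most $10$ when $n$ is large.

If $H=-\infty$ almost everywhere, then $\tau_n(z)\to-\infty$, so $y(z)>\tau_n(z)+C+D$ for large $n$ and (2.5) applies.

If $H$ is a height function, then $\tau_n(z)=H(z)+1/n$ for large $n$. The function $\dist(z,\Lambda_t)$ is monotone in $t$ and $1$-Lipschitz in $z$. By considering a countable dense set of points $z$, we find a countable set $E\subset\R$ such that $t\mapsto\dist(z,\Lambda_t)$ is continuous at each $t\notin E$, for every $z$. Since $H$ is uniformly distributed modulo $1$, we have $H(z)\notin E$ almost everywhere. Now $\dist(z,\Lambda_t)=0$ for $t<H(z)$, so continuity gives $\dist(z,\Lambda_{\tau_n(z)})\to0$. Again (2.5) applies.

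\smallskip
{\it Case 2: no height function exists.} Then almost every $z$ lies in $U_t$ for all $t$. We claim also that
$$\inf_{j\ge0}s_j(z)=\inf_{j\le0}s_j(z)=-\infty\qquad\text{almost everywhere.} \tag4$$
Let $\eta=\inf_{j\ge0}s_j$, so that $\eta=\min(y,\ \eta\circ F-\alpha)$. If $\eta$ is not almost everywhere $-\infty$, then by ergodicity it is almost everywhere finite, and
$$0\le\eta\circ F-\eta-\alpha\le D .$$
By (1.6), applied to the function $\eta-y$ on $\T^2$, the middle term has the same integral as $y\circ F-y-\alpha$, namely zero. So it vanishes almost everywhere, and $\eta$ is a height function, contrary to assumption. The same argument with $F^{-1}$ and $-\alpha$ handles the other infimum.

For $z$ satisfying (4), let $l(t,z)$ be the number of elements in the largest interval of integers which contains $0$ and on which $s_j(z)\ge t$. We set $l(t,z)=0$ if $y(z)<t$. This number is finite, nonincreasing in $t$, and tends to infinity as $t\to-\infty$. For $\theta\in\R$ define
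$$\tau_n(z,\theta)=\min\{t\in\theta+\Z : l(t,z)\le n\},\qquad Y_n(z,\theta)=X_{\tau_n(z,\theta)}(z).$$
Then $\tau_n(z,\theta)\to-\infty$ as $n\to\infty$, and $Y_n$ descends to $\T^2\times\T^1$. The map $g(z,\theta)=(f(z),\theta+\alpha)$ preserves the product of $\mu$ and Lebesgue measure.

Write $\tau=\tau_n(z,\theta)$ and $\tau'=\tau_n(Fz,\theta+\alpha)-\alpha$, so that
$$Y_n\circ g-Y_n=X_{\tau'+\alpha}(Fz)-X_\tau(z).$$
For $t\le\min(s_0(z),s_1(z))$ we have $l(t+\alpha,Fz)=l(t,z)$. Hence if either of $\tau,\tau'$ is at most $\min(s_0(z),s_1(z))$, then $\tau=\tau'$. In that event (3) gives $|Y_n\circ g-Y_n|\le B$.

Otherwise, for each $t\in\{\tau,\tau'\}$ we have $y(z)<t$ or $y(Fz)<t+\alpha$. So one of $|X_t(z)|$ and $|X_{t+\alpha}(Fz)|$ is at most $1$, and by (3) both are at most $1+B$. In all cases, therefore,
$$|Y_n\circ g-Y_n|\le2+2B,$$
and by (1.6) the integral of $Y_n\circ g-Y_n$ is zero.

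For almost every $(z,\theta)$ and all large $n$ we have $\tau=\tau'$ and $y(z)>\tau+C+D$. Then (3) and (2.5) show that $Y_n\circ g-Y_n$ is within $10$ of $m(\theta)-\Delta(z)$. Integrating and using Fatou's lemma gives the result. \qed
\enddemo

\demo{Proof of (2.1)} Suppose the maximum $\alpha$ is attained on an edge with endpoints $(a,\alpha)$ and $(b,\alpha)$, where $a<b$. Let $q\ge1$. The maximum of $y$ on $\cR(F^q)$ is the irrational number $q\alpha$. The vectors $(qa,q\alpha)$ and $(qb,q\alpha)$ are extreme points of $\cR(F^q)$, so they are rotation vectors of ergodic measures of $f^q$. By (2.6), applied to $F^q$, both $qa$ and $qb$ lie within $10$ of the same number. Thus $q(b-a)\le20$ for every $q$, which is impossible. \qed
\enddemo

\heading \S3 Realizing the Admissible Intervals \endheading

This section proves (2.2). We use two classical results. The theorem of Oxtoby and Ulam [OU] says that a probability measure on $\T^2$ with full support and no atoms is carried to Lebesgue measure by a homeomorphism. Composing with a linear automorphism, we may take this homeomorphism homotopic to the identity. The theorem of Herman [H] implies that a $C^\infty$ circle diffeomorphism whose rotation number is a quadratic irrational is $C^\infty$ conjugate to a rotation.

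The new case is (c), and it comes from the following.

\proclaim{(3.1) Proposition} Every interval on a line of irrational slope without rational points is the rotation set of a lift of a minimal homeomorphism.
\endproclaim

\demo{Proof of (2.2)} In case (a) we may assume $I=[a,b]\times\{p/q\}$. Take $F(x,y)=(x+\varphi(y),\,y+p/q)$, where $\varphi$ is continuous, has period $1/q$, and has range $[a,b]$.

In case (b) we use the example of Katok described in [FM]. Let $I$ join $\nu$ to $\nu+v$, with $q\nu\in\Z^2$. Let $g$ be the multiple of $\dist(\cdot,q^{-1}\Z^2)$ for which $\int_{\T^2}1/g=1$. Let $F$ be the time one map of the vector field $gv$, followed by translation by $\nu$. The induced map preserves the probability measure with density $1/g$, whose rotation vector is $\nu+v$. The zeros of $g$ have rotation vector $\nu$. So $I\subset\cR(F)$.

Conversely, $F^n(z)-z=n\nu+\sigma v$ with $\sigma\ge0$, and for every $M>0$,
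$$n\ge\int_0^\sigma\min\bigl(M,\,1/g(z+uv)\bigr)\,du .$$
The linear flow in the direction $v$ is uniquely ergodic. So the right side divided by $\sigma$ tends to $\int_{\T^2}\min(M,1/g)$ as $\sigma\to\infty$, uniformly in $z$. Letting $M\to\infty$ shows that all limits of $\sigma/n$ are at most $1$. Hence $\cR(F)=I$, and the Oxtoby--Ulam theorem gives an area preserving conjugate.

In case (c), take the minimal homeomorphism of (3.1). Any invariant probability measure has full support and no atoms, so the Oxtoby--Ulam theorem applies again. \qed
\enddemo

We prove (3.1) by successive conjugations, in the spirit of Anosov and Katok [AK]. The first lemma gives a diffeomorphism of $\T^2$ which makes all directions in a given cone nearly parallel. All intervals $J,J'$ below are compact intervals of real numbers, and smooth means $C^\infty$.

\proclaim{(3.2) Lemma} Let $s_*\in J'\subset\operatorname{int}J$. There are $\eta>0$ and a continuous function $w:\T^2\to\operatorname{int}J$, with $w(x,t)=s_*$ for $0\le t\le\eta$, having the following property. For each $\eps>0$ there is a smooth $\psi:\T^2\to\R^2$ such that $Q(q)=\Id+D\psi(q)$ is invertible for all $q\in\T^2$, and for $s\in J'$ the vector $Q(q)^{-1}(s,1)$ is a positive multiple of a vector $(\lambda(q,s),1)$ with
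$$|\lambda(q,s)-w(q)|<\eps .$$
\endproclaim

\demo{Proof} Choose rationals $\beta_1,\beta_2\in\operatorname{int}J$ with $\beta_1<\min J'$ and $\beta_2>\max J'$. Let $n$ be a common denominator and put $k=n(\beta_2-\beta_1)$. Choose $\kappa>1$ so that both numbers $s_*+\kappa(\beta_i-s_*)$ lie in $\operatorname{int}J$. For small $\eta>0$ there is a smooth $\chi:\R\to\R$ with
$$\chi(t+1/k)=\chi(t)+1/k,\qquad 0\le\chi'\le\kappa,\qquad \chi^{-1}(0)=[0,\eta].$$
For $i=1,2$ let $\Gamma_i$ be the union of the graphs
$$x=s_*t+(\beta_i-s_*)\chi(t)+j/n,\qquad j\in\Z .$$
These sets are closed and $\Z^2$-invariant. They meet only where $k\chi(t)\in\Z$, and there $\chi'(t)=0$. Let $d_i$ be the distance to $\Gamma_i$. Define $w=s_*$ on $\Gamma_1\cap\Gamma_2$, and elsewhere
$$w=s_*+\chi'(t)\,\frac{(\beta_1-s_*)d_2+(\beta_2-s_*)d_1}{d_1+d_2}.$$
The fraction is bounded, so $w$ is continuous. It takes values in $\operatorname{int}J$ and equals $s_*$ for $0\le t\le\eta$. Each graph in $\Gamma_i$ solves $dx/dt=w$ and has asymptotic slope $\beta_i$.

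Given $\eps$, choose a smooth $w_0$ on $\T^2$ with $|w_0-w|<\eps/2$. The rotation number $R(u)$ of the equation $dx/dt=w_0+u$ is continuous and nondecreasing in $u$. Comparison with the graphs above gives $R(-\eps/2)\le\beta_1$ and $R(\eps/2)\ge\beta_2$. So there are $u_1<u_2$ in $[-\eps/2,\eps/2]$ such that the numbers $R_i=R(u_i)$ are quadratic irrationals and $J'\subset[R_1,R_2]$.

Apply Herman's theorem to the two time one maps, and extend each conjugacy to be constant along solutions. This gives smooth functions $h_1,h_2$ on $\R^2$ such that $h_i-(x-R_it)$ is $\Z^2$-periodic, $\partial h_i/\partial x>0$, and $dh_i(w_0+u_i,1)=0$. Define $\Psi=(\Psi_1,\Psi_2)$ by
$$\Psi_1-R_i\Psi_2=h_i,\qquad i=1,2.$$
Then $\psi=\Psi-\Id$ is periodic. Since $dh_1(w_0+u_2,1)>0$ and $dh_2(w_0+u_1,1)<0$, the matrix $Q=D\Psi$ takes $(w_0+u_i,1)$ to a positive multiple of $(R_i,1)$ for $i=1,2$. Hence $Q$ is invertible. For $s\in[R_1,R_2]$, the vector $Q^{-1}(s,1)$ is a positive multiple of $(\lambda,1)$ with $w_0+u_1\le\lambda\le w_0+u_2$. \qed
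\enddemo

Now fix an interval $I=\{v+se : a\le s\le b\}$ as in (3.1). Define $\iota:\R^2\to\R^3$ by $\iota(x,t)=(xe+tv,\,t)$, and let $P$ be its image. The hypothesis on the line says exactly that $P\cap\Z^3=\{0\}$. By Kronecker's theorem, this has the following consequence.

\smallskip\noindent
$(**)$ As $A$ ranges over the integer $2\times3$ matrices, the products $A\iota$ are dense in the real $2\times2$ matrices.
\smallskip

No nonzero integer linear form vanishes on $P$, so each vanishes on $\iota(s,1)$ for at most one $s$. We can therefore fix $s_*\in(a,b)$ for which the linear flow on $\T^3$ in the direction $\iota(s_*,1)$ is minimal. We write $\partial$ for the derivative in the direction $\iota(1,0)$.

A {\it slope field\/} is a continuous function $W:\T^3\to\R$ which is uniformly Lipschitz along the lines parallel to $\iota(1,0)$. On a plane $p+P$, the orbits of the vector field $\iota(W,1)$ are the solutions of $dx/dt=W(p+\iota(x,t))$. These are unique, so $W$ defines a continuous flow on $\T^3$.

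The time one map of the lifted flow carries $\R^2\times\{0\}$ to $\R^2\times\{1\}$. It defines a lift $F_W$ of a torus homeomorphism homotopic to the identity, and
$$F_W^n(z)-z=nv+\Bigl(\int_0^nW\,dt\Bigr)e,$$
where the integral is taken along the orbit of $(z,0)$. Thus $\cR(F_W)=\{v+se : s\in S(W)\}$, where $S(W)$ is the set of limits of the averages $\frac1n\int_0^nW\,dt$. If the flow is minimal, so is this homeomorphism.

A {\it stage\/} is a triple $(J,\Theta,V)$ as follows. The interval $J$ contains $[a,b]$ in its interior. The map $\Theta$ is a smooth diffeomorphism of $\R^3$ such that $\Theta-\Id$ is $\Z^3$-periodic with values in $P$. The function $V:\T^3\times J\to\R$ is smooth, and $D\Theta_p$ takes $\iota(V(p,s),1)$ to a positive multiple of $\iota(s,1)$ for all $p$ and $s$.

\proclaim{(3.3) Lemma} Let $(J,\Theta,V)$ be a stage, let $[a,b]\subset\operatorname{int}J'$ and $J'\subset\operatorname{int}J$, and let $\delta>0$. There is a stage $(J',\Theta',V')$ such that
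\roster
\item"(i)" for every $p$, the interval $V'(p,J')$ lies in $V(p,J)$ and has length less than $\delta$;
\item"(ii)" $\sup|\partial V'|\le\sup|\partial V|+\delta$;
\item"(iii)" if $W$ is a slope field with $W(p)\in V'(p,J')$ for all $p$, then every orbit of $W$ is $\delta$-dense in $\T^3$.
\endroster
\endproclaim

\demo{Proof} The map $\Theta$ carries the flow of $V(\cdot,s_*)$ to a time change of a minimal linear flow. So there is $T>0$ such that all its orbit segments of duration $T$ are $\delta/2$-dense. By Gronwall's inequality there is $\delta_1>0$ with the following property: an orbit segment of duration $T$ of any slope field $W$ is $\delta$-dense, provided $|W-V(\cdot,s_*)|<\delta_1$ along it.

Take $w$ and $\eta$ from (3.2). Choose $\eps$ so that the $\eps$-neighborhood of $w(\T^2)$ lies in $J$, and so that
$$|s-s'|<2\eps\quad\Longrightarrow\quad|V(p,s)-V(p,s')|<\min(\delta,\delta_1).$$
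Take the corresponding $\psi$ and $Q$.

By $(**)$ there are integer matrices $A$ with $A\iota=rL$, where $r>0$ is as small as we like and $L$ is as close to the identity as we like. Put
$$\Phi(p)=p+\iota\,(rL)^{-1}\psi(Ap),\qquad \Theta'=\Phi\circ\Theta .$$
Then $\Phi-\Id$ is periodic with values in $P$, and
$$D\Phi_p\circ\iota=\iota\circ L^{-1}Q(Ap)L .$$
Also $D\Phi_p$ induces the identity on $\R^3/P$. So $\Phi$ is a proper local diffeomorphism of $\R^3$, and hence a diffeomorphism.

For $L$ close to the identity and $s\in J'$, the vector $L^{-1}Q(q)^{-1}L(s,1)$ is a positive multiple of a vector $(\lambda_L(q,s),1)$ with $|\lambda_L(q,s)-w(q)|<\eps$. The function $\lambda_L$ is smooth, with first derivatives bounded independently of $L$ and $r$. Set
$$q(p)=A\Theta(p),\qquad V'(p,s)=V\bigl(p,\lambda_L(q(p),s)\bigr).$$
By the chain rule $(J',\Theta',V')$ is a stage, and (i) holds by the choice of $\eps$.

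Since $D\Theta$ preserves $P$ and $A\iota=rL$, we have $|\partial q|=O(r)$. Hence $|\partial V'|\le\sup|\partial V|+O(r)$, which gives (ii) for small $r$.

For (iii), write $W(p)=V(p,\sigma(p))$ with $|\sigma(p)-w(q(p))|<\eps$. Along an orbit $p(t)$ of $W$, the velocity of $\Theta(p(t))$ is $\iota(u)$, where $u$ lies in a compact subset of the open upper half plane depending only on the given stage. The velocity of $q(p(t))$ is $rLu$. For $L$ close to the identity, its second coordinate lies between $c_1r$ and $c_2r$, where $c_1,c_2>0$ depend only on the given stage.

So the second coordinate of $q(p(t))$ crosses some interval $[j,j+\eta]$ with $j\in\Z$, and takes time at least $\eta/(c_2r)$ to do so. This exceeds $T$ when $r$ is small. During the crossing $w(q(p(t)))=s_*$, and therefore $|W-V(\cdot,s_*)|<\delta_1$. The orbit is thus $\delta$-dense. \qed
\enddemo

\demo{Proof of (3.1)} Let $J_k=[a-2^{-k},\,b+2^{-k}]$. Start with $\Theta_0=\Id$ and $V_0(p,s)=s$, and apply (3.3) repeatedly with $\delta=2^{-k}$ to obtain stages $(J_k,\Theta_k,V_k)$.

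By (i), the intervals $V_k(p,J_k)$ are nested and shrink to a point $W(p)$. Moreover, both $V_k(\cdot,a)$ and $V_k(\cdot,b)$ converge uniformly to $W$. By (ii), $W$ is a slope field, and by (iii) its flow is minimal. It remains to show that $S(W)=[a,b]$.

Since $W(p)\in V_k(p,J_k)$, the image under $\Theta_k$ of an orbit of $W$ has its velocity in the closed convex cone spanned by the vectors $\iota(s,1)$, $s\in J_k$. Its displacement over any time interval lies in the same cone. As $\Theta_k-\Id$ is bounded, it follows that $S(W)\subset J_k$. This holds for every $k$, so $S(W)\subset[a,b]$.

Suppose $b\notin S(W)$. Then for some $n$ we have $\int_0^nW\,dt<nb-2$ along every orbit starting on $\R^2\times\{0\}$. By Gronwall's inequality, for large $k$ the corresponding integrals for the slope field $V_k(\cdot,b)$ are all less than $nb-1$. Hence $S(V_k(\cdot,b))$ lies below $b-1/n$. But $\Theta_k$ carries the orbits of this field to lines in the direction $\iota(b,1)$, so $S(V_k(\cdot,b))=\{b\}$. This contradiction shows that $b\in S(W)$.

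In the same way $a\in S(W)$. By convexity, $\cR(F_W)=I$. \qed
\enddemo

\Refs
\widestnumber\key{KPS}

\ref\key AK \by D. V. Anosov and A. B. Katok \paper New examples in smooth ergodic theory. Ergodic diffeomorphisms \jour Trans. Moscow Math. Soc. \vol 23 \yr 1970 \endref

\ref\key F \by J. Franks \paper The rotation set and periodic points for torus homeomorphisms \paperinfo arXiv:math/9605228 \endref

\ref\key FM \by J. Franks and M. Misiurewicz \paper Rotation sets of toral flows \jour Proc. Amer. Math. Soc. \vol 109 \yr 1990 \endref

\ref\key H \by M. R. Herman \paper Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations \jour Publ. Math. IH\'ES \vol 49 \yr 1979 \endref

\ref\key JZ \by L. B. Jonker and L. Zhang \paper Torus homeomorphisms whose rotation sets have empty interior \jour Ergodic Theory Dynam. Systems \vol 18 \yr 1998 \endref

\ref\key Ko \by A. Kocsard \paper On the dynamics of minimal homeomorphisms of $\T^2$ which are not pseudo-rotations \paperinfo arXiv:1611.03784 \endref

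\ref\key KK \by A. Kocsard and A. Koropecki \paper Free curves and periodic points for torus homeomorphisms \paperinfo arXiv:0712.0643 \endref

\ref\key KP \by A. Kocsard and F. Pereira-Rodrigues \paper Rotational deviations and invariant pseudo-foliations for periodic point free torus homeomorphisms \jour Math. Z. \vol 290 \yr 2018 \endref

\ref\key KPS \by A. Koropecki, A. Passeggi and M. Sambarino \paper The Franks--Misiurewicz conjecture for extensions of irrational rotations \paperinfo arXiv:1611.05498 \endref

\ref\key Kw \by J. Kwapisz \paper A priori degeneracy of one-dimensional rotation sets for periodic point free torus maps \jour Trans. Amer. Math. Soc. \vol 354 \yr 2002 \endref

\ref\key LT \by P. Le Calvez and F. A. Tal \paper Forcing theory for transverse trajectories of surface homeomorphisms \jour Invent. Math. \vol 212 \yr 2018 \endref

\ref\key M \by J. N. Mather \paper Topological proofs of some purely topological consequences of Carath\'eodory's theory of prime ends \inbook Selected Studies \publ North-Holland \yr 1982 \endref

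\ref\key MZ \by M. Misiurewicz and K. Ziemian \paper Rotation sets for maps of tori \jour J. London Math. Soc. \vol 40 \yr 1989 \endref

\ref\key OU \by J. C. Oxtoby and S. M. Ulam \paper Measure-preserving homeomorphisms and metrical transitivity \jour Ann. of Math. \vol 42 \yr 1941 \endref

\ref\key PS \by A. Passeggi and M. Sambarino \paper Deviations in the Franks--Misiurewicz conjecture \paperinfo arXiv:1803.03294 \endref

\endRefs

\enddocument
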